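# Every closed manifold of dimension at least three is almost nonpositively curved

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed connected smooth manifold of dimension at least three carries Riemannian metrics with sectional curvature at most $\varepsilon$ and diameter at most $\varepsilon$, for every $\varepsilon>0$. More generally, the distance function of any Riemannian metric on such a manifold is a uniform limit of distance functions of metrics with sectional curvature at most $\varepsilon$. This extends three-dimensional results of Gromov, Buser–Gromoll and Bavard to all dimensions, and answers a question of Frigerio, Lafont and Sisto.

## 1. Introduction

A closed manifold is *almost nonpositively curved* if, for every $\varepsilon>0$, it has a Riemannian metric whose sectional curvature and diameter satisfy $K\cdot\operatorname{diam}^2\le\varepsilon$. The basic question is what this condition says about the topology. The best previous results are these.

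- With a lower curvature bound added, the Cartan–Hadamard theorem survives. Fukaya and Yamaguchi [FY] proved that if $\operatorname{diam}M^n\le D$ and $-1\le K\le\varepsilon_n(D)$, then the universal cover of $M$ is diffeomorphic to $\mathbb R^n$.
- Without it, Gromov [Gr, 1.6] discovered in 1978 that $S^3$ is almost nonpositively curved. Buser and Gromoll [BG] gave a detailed proof.
- Bavard [Ba] extended this to closed 3-manifolds.
- Galaz-García [GG] constructed a family of examples in dimension four.

Frigerio, Lafont and Sisto [FLS, §12.3] ask whether their high-dimensional graph manifolds, some of which have no nonpositively curved metric, are almost nonpositively curved. They call the class of almost nonpositively curved manifolds "very mysterious", and note that the only manifolds known to lie outside it are $S^2$ and $\mathbb{RP}^2$. To my knowledge, the general question was open in every dimension $n\ge4$.

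We show that these two surfaces are the only exceptions.

**Theorem A.** *Let $M$ be a closed connected smooth manifold of dimension $n\ge3$. For every $\varepsilon>0$, $M$ has a smooth Riemannian metric with $K\le\varepsilon$ and $\operatorname{diam}\le\varepsilon$.*

This applies, for example, to all graph manifolds of [FLS], to exotic spheres, and to $\mathbb{CP}^m$ for $m\ge2$. In fact the whole distance function can be prescribed up to a small error.

**Theorem B.** *Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge3$. For every $\varepsilon>0$ there is a smooth Riemannian metric $g'$ on $M$ with $K_{g'}\le\varepsilon$ and*
$$|d_{g'}(x,y)-d_g(x,y)|\le\varepsilon\qquad\text{for all }x,y\in M.$$

These are counterparts for sectional curvature of Lohkamp's existence and density theorems for negative Ricci curvature [L1, L2]. By the Cartan–Hadamard theorem, $K\le\varepsilon$ cannot be replaced by $K\le0$.

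Both theorems rest on a version with boundary. Call a metric *collared* if it is a product $h+dt^2$ near the boundary. Call a compact connected manifold $X$ *shrinkable* if the following holds:

> For every metric $h$ on $\partial X$, every $\varepsilon>0$, and all sufficiently large $R$, there is a collared metric on $X$ with boundary metric $R^2h$, with $K\le\varepsilon$, and with $\operatorname{diam}X\le\varepsilon$.

**Theorem C.** *Every compact connected smooth manifold of dimension $n\ge3$ is shrinkable.*

Theorem A is the case $\partial X=\emptyset$.

**Outline.** In §3 we give a long thin flat solid torus a new metric of small diameter, without changing it near the boundary. The twisted filling used there is a version of the surgery of Gromov and Buser–Gromoll. Its topological effect is cancelled by the annulus twist of 3-manifold topology. In §4 we deduce a similar statement for a thin neighbourhood of a surface.

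Taking products gives shortcuts in dimension $n$, but only where the metric nearly splits off a closed factor of dimension $n-3$. A general metric has no such splitting at the scale needed, and this is the main difficulty. In §5 we overcome it for $T^{n-2}\times D^2$ with an arbitrary boundary metric. We change that metric by one rank-one form at a time, an idea borrowed from Nash [Na]. Each such change leaves a family of hypersurfaces undeformed, and the shortcuts can be placed along them.

In §6 we show that shrinkable manifolds can be glued along parts of their boundaries, because the resulting singularity has cone angle $3\pi>2\pi$. We then assemble every manifold from copies of $T^{n-2}\times D^2$. Theorem B is proved in §7.

The proofs use only standard Riemannian geometry and differential topology. In particular they do not rely on the earlier three-dimensional results.

## 2. Conventions

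The letter $C$ denotes a constant depending at most on $n$; it may change from line to line. The diameter of a subset is measured in the ambient manifold unless it is called intrinsic. We write $S^1_L$ for the circle of length $L$, $D_\tau$ for the Euclidean disc of radius $\tau$, and $T^k=(\mathbb R/\mathbb Z)^k$.

Collared metrics with isometric boundaries glue to a smooth metric. For $\varepsilon\ge0$, a Riemannian product of manifolds with $K\le\varepsilon$ has $K\le\varepsilon$.

**Perturbations.** For a metric $g$ and a symmetric 2-tensor $b$, put $\|b\|_g=|b|+|\nabla b|+|\nabla^2b|$, computed pointwise using $g$. Let $|K_g|$ be the largest absolute value of a sectional curvature at a point. The formula for the curvature of $g+b$ gives
$$|K_{g+b}|\le C\big(|K_g|+\|b\|_g\big)\qquad\text{wherever }\|b\|_g\le\tfrac12.\tag{1}$$
Under scaling,
$$\|R^2b\|_{R^2g}=|b|_g+R^{-1}|\nabla b|_g+R^{-2}|\nabla^2b|_g.\tag{2}$$

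**Smoothed maxima.** Let $\omega$ be a smooth even convex function equal to $|t|$ outside a small interval about $0$. Put
$$\widetilde{\max}(f_1,f_2)=\tfrac12(f_1+f_2)+\tfrac12\,\omega(f_1-f_2).$$
This is at least $\max(f_1,f_2)$, with equality except where $|f_1-f_2|$ is small. The interval is always taken as small as needed.

If $\kappa\ge0$ and $f_i''\ge-\kappa f_i$ for $i=1,2$, then $f=\widetilde{\max}(f_1,f_2)$ satisfies $f''\ge-\kappa f$. Indeed, $f''$ is at least a convex combination of $f_1''$ and $f_2''$. Recall that $dr^2+f(r)^2d\phi^2$ has curvature $-f''/f$.

## 3. Shortening a circle in dimension three

**Lemma 3.1.** *Let $L,\varepsilon>0$ and $0<a\le1$. There is a solid torus $V$ with a collared metric such that $K\le\varepsilon$, $\operatorname{diam}V\le20$, and $\partial V=S^1_L\times S^1_a$ isometrically. If $\lambda,\mu\in H_1(\partial V)$ are the classes of the first and second factors, then the meridian of $V$ is $\mu+j\lambda$ for some integer $j$.*

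*Proof.* **Step 1: a disc with a nearly dense closed geodesic.** Let $\rho\ge10$ be large in terms of $\varepsilon$. Choose an integer $q\ge2\pi\rho$, and put $A=A_0+1/q$ with $A_0$ a large integer. Define $f$ on $[-1,\pi\rho]$ by
$$f(r)=\begin{cases}\widetilde{\max}\big(r+1,\ A\rho\sin(r/\rho)\big),& r\le\frac12,\\ A\rho\sin(r/\rho),&\frac12\le r\le\pi\rho-\frac12,\\ \widetilde{\max}\big(A\rho\sin(r/\rho),\ L/2\pi\big),& r\ge\pi\rho-\frac12.\end{cases}$$
For large $A_0$ this function is smooth. It equals $r+1$ near $-1$ and $L/2\pi$ near $\pi\rho$. So $dr^2+f^2d\phi^2$, with $\phi\in\mathbb R/2\pi\mathbb Z$, is a smooth collared metric on a disc $\Delta$. It has boundary length $L$ and curvature at most $\rho^{-2}$.

The zone $\frac12<r<\pi\rho-\frac12$ is locally a round sphere of radius $\rho$, with longitude $\psi=A\phi\in\mathbb R/2\pi A\mathbb Z$. A great circle passing at distance $1$ from the poles is the graph of a $2\pi$-periodic function $r(\psi)$ with range $[1,\pi\rho-1]$. Since $A$ is rational, this graph defines an immersed closed geodesic $\gamma$ in $\Delta$.

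The image of $\gamma$ is invariant under translation of $\psi$ by $2\pi$ and by $2\pi A$, hence by $2\pi/q$. It therefore meets each parallel with $r\in[1,\pi\rho-1]$ in a set with gaps at most $2\pi\rho/q\le1$. So every point of $\Delta$ is within distance $3$ of $\gamma$.

Parametrize $\gamma$ by arclength $x\in S^1_{\ell_0}$, and put
$$c(x)=(\gamma(x),\,ax/\ell_0)\in\Delta\times S^1_a.$$
This closed geodesic is embedded, because it is a section of the projection to $S^1_a$. Every point of $\Delta\times S^1_a$ is within distance $4$ of $c$.

**Step 2: flattening near $c$.** Let $(x,u)$ be Fermi coordinates along $\gamma$, and let $z$ be the coordinate on $S^1_a$. They define an immersion into $\Delta\times S^1_a$, which pulls the metric back to
$$g_0-\sin^2(u/\rho)\,dx^2,\qquad g_0=dx^2+du^2+dz^2.$$
The immersion is injective on the closed line $\{u=0,\ z=ax/\ell_0\}$. It therefore embeds the $g_0$-tube of some radius $\sigma<\frac12$ about this line. With the metric $g_0$, the tube is a product $S^1_\ell\times D_\sigma$. Let $t$ be arclength on $S^1_\ell$, and let $(s,\theta)$ be polar coordinates on $D_\sigma$.

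Fix a cutoff function $\chi$ equal to $0$ on $[0,\frac12]$ and to $1$ near $1$. Replace the metric on the tube by
$$g_0-\chi(s/\sigma)\sin^2(u/\rho)\,dx^2.$$
For $i=0,1,2$, the $i$-th derivatives of $\sin^2(u/\rho)$ on the tube are at most $2\sigma^{2-i}\rho^{-2}$, and those of the cutoff are at most $C\sigma^{-i}$. By (1), the new metric has $|K|\le C\rho^{-2}$ on the tube, with $C$ independent of $\sigma$. This is at most $\varepsilon$ by the choice of $\rho$. On $\{s\le\sigma/2\}$ the metric is now $ds^2+s^2d\theta^2+dt^2$.

**Step 3: a twisted filling.** Let $k$ be a large integer and put $\eta=\ell/(2\pi k)$. Remove $\{s<\sigma/4\}$. On $\{\sigma/4\le s\le\sigma/2\}$ use the metric
$$ds^2+s^2d\theta^2+\big(dt+\eta\chi_1(s)\,d\theta\big)^2,$$
where $\chi_1$ is a fixed function equal to $1$ near $\sigma/4$ and to $0$ near $\sigma/2$. As $k\to\infty$ this converges smoothly to the flat metric. So it has $K\le\varepsilon$ for large $k$.

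Pass to the universal cover of a collar of the new boundary torus, and put $\zeta=t+\eta\theta$. The metric becomes $ds^2+s^2d\theta^2+d\zeta^2$. The old meridian $m$ and the $t$-circle $l$ act on $(\theta,\zeta)$ by the translations
$$m=(2\pi,\ \ell/k),\qquad l=(0,\ \ell).$$
Thus $m$ and $km-l=(2\pi k,0)$ form a basis of the deck group.

Let $D'$ be the disc with metric
$$ds^2+\widetilde{\max}\big(s,\ (s+1)/k\big)^2d\theta^2,\qquad -1\le s\le\sigma/4,\quad\theta\in\mathbb R/2\pi k\mathbb Z.$$
It is smooth at its centre $s=-1$ and has $K\le0$. For large $k$ the metric equals $ds^2+s^2d\theta^2$ near the boundary. The screw motion $m$ acts freely on $D'\times\mathbb R$, and the quotient is a solid torus $W$ with $K\le0$ and meridian $km-l$. It fits smoothly onto the new boundary. Let $V$ be the resulting manifold.

The core of $W$ has length $\ell/k$, so $\operatorname{diam}W\le4$ once $k\ge\ell$. Outside $W$, lengths have changed by a factor of at most $2$. By Step 1, every point of $V$ is within distance $8$ of $W$. Hence $\operatorname{diam}V\le20$.

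**Step 4: topology.** Since $\Delta$ is a disc, the section $c$ is isotopic to the core of $\Delta\times S^1_a$. The complement of its tube is therefore $T^2\times[0,1]$. In its homology, $m=\pm\lambda$ and $l=\pm\mu+i\lambda$ for some integer $i$. So $V$ is a solid torus, and its meridian $km-l$ has the form $\pm(\mu+j\lambda)$. ∎

We have no control over $j$, but two copies of $V$ cancel each other.

**Proposition 3.2.** *For all $L,\tau,\varepsilon>0$ there is a metric on $D_\tau\times S^1_L$ that equals the flat product metric near the boundary and has $K\le\varepsilon$ and diameter at most $C\tau$.*

*Proof.* By scaling we may assume $\tau=1$. Take polar coordinates $(s,\theta)$, $s\le\frac14$, about each of the points $(\pm\frac12,0)\in D_1$. Replace each of these two small discs by the annulus
$$ds^2+\widetilde{\max}(s,\tfrac1{10})^2d\theta^2,\qquad0\le s\le\tfrac14.$$
The result is a fixed pair of pants $P$ with $K\le0$. Its metric is unchanged near $\partial D_1$. It is collared along the two new boundary circles $\mu_1,\mu_2$, which have length $a=\pi/5$. Orient both counterclockwise.

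Attach a copy of the solid torus $V$ of Lemma 3.1 to each inner boundary torus of $P\times S^1_L$. For the first use the obvious isometry. For the second compose it with a reflection of $S^1_L$. The two meridians are then $\mu_1+j\lambda$ and $\mu_2-j\lambda$. The resulting manifold has $K\le\varepsilon$. Its diameter is at most $C$, since every slice $P\times\{t\}$ meets both copies of $V$.

There is a smooth map $w:P\to S^1_L$ that vanishes near $\partial D_1$ and has degrees $j$ and $-j$ on $\mu_1$ and $\mu_2$. The diffeomorphism $(x,t)\mapsto(x,t+w(x))$ of $P\times S^1_L$ takes $\mu_1,\mu_2$ to the two new meridians. It therefore extends to a diffeomorphism from $D_1\times S^1_L$ to the new manifold, equal to the identity near the boundary. Pull back the metric. ∎

## 4. Shortening a surface

Let $(S,g_S)$ be a Riemannian surface diffeomorphic to a plane or an open annulus. Let $\Omega\subset S$ be a compact connected subsurface with smooth boundary. Give $S\times\mathbb R$ the scaled metric $R^2(g_S+dz^2)$, and let $U_r$ be the closed $r$-neighbourhood of $\Omega\times\{0\}$ in this metric.

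**Proposition 4.1.** *Let $\tau,\varepsilon>0$. For all large $R$ there is a metric on $U_\tau$ that equals the scaled product metric near $\partial U_\tau$ and has $K\le\varepsilon$ and intrinsic diameter at most $C\tau$.*

The constant $C$ does not depend on $\Omega$; only the threshold for $R$ does.

*Proof.* Cover $\Omega$ by the images of finitely many smooth embeddings $\alpha_1,\dots,\alpha_m:S^1\times[0,1]\to\Omega$. Let $\Lambda\ge1$ be a common bi-Lipschitz constant for them.

Any finite subset of $\Omega$ lies on a smooth simple closed curve in $\Omega$, tangent to $\partial\Omega$ where it meets it. Choose such a curve $\beta$ that meets both boundary circles of every $\alpha_i$. Every simple closed curve separates $S$, so $\beta$ meets every circle $\alpha_i(S^1\times\{t\})$.

From now on lengths are measured in the scaled metric. Put $J=\lceil\Lambda R/\tau\rceil$, and consider these closed curves in $U_\tau$:

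- the curve $\beta$, at height $0$;
- the circles $\alpha_i(S^1\times\{j/J\})$, for $0\le j\le J$, at height $i\tau/(2m)$.

Put $\sigma=\tau/(20m\Lambda^2)$, which is independent of $R$. For large $R$ the curves are at mutual distance at least $10\sigma$.

Before scaling, their projections to $S$ belong to a fixed compact family of smooth embedded curves. So for large $R$ their $2\sigma$-tubes are embedded. In Fermi coordinates, the metric on each tube differs from that of a flat product $D_{2\sigma}\times S^1_L$ by $O(1/R)$ in $C^2$, uniformly over the curves.

Using a cutoff, make the metric exactly this flat product on each $\sigma$-tube, without changing it near the boundary of the $2\sigma$-tube. By (1), the curvature remains $O(1/R)$. Now apply Proposition 3.2 to each $\sigma$-tube. The resulting metric has $K\le\varepsilon$, and each $2\sigma$-tube has intrinsic diameter at most $C\sigma$.

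A path in $U_\tau$ of old length at most $\sigma$ meets at most one $2\sigma$-tube. Its endpoints are therefore at new distance at most $C\sigma$. By subdivision, the endpoints of a path of old length at most $3\tau$ are at new distance at most $C\tau$.

Every point of $U_\tau$ is joined by such a path to one of the circles, and every circle is joined to $\beta$ by a vertical segment of length at most $\tau$. Each of the curves has new diameter at most $C\sigma$. This proves the diameter bound. ∎

**Corollary 4.2.** *Let $n\ge3$ and $\varepsilon>0$. Let $\Omega$ be a disc or an annulus with a collared metric, and let $h$ be the boundary metric of the Riemannian product $\Omega\times T^{n-2}$. For all large $R$, $\Omega\times T^{n-2}$ has a collared metric with boundary metric $R^2h$ and $K\le\varepsilon$, in which every slice $\Omega\times\{x\}$ has diameter at most $\varepsilon$.*

*Proof.* It suffices to treat $n=3$, and then take the product with the scaled flat torus $T^{n-3}$. Extend $\Omega$ by cylinders to a surface $S$, and scale by $R$. Let $\Omega^+$ be the $2\tau$-neighbourhood of $\Omega$ in $S$.

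Choose equally spaced points $\theta_j$ of the circle, with scaled spacing between $3\tau$ and $4\tau$. Apply Proposition 4.1 to the disjoint $\tau$-neighbourhoods of the surfaces $\Omega\times\{\theta_j\}$ in $\Omega^+\times T^1$.

Given $\theta$, let $\theta_j$ be a nearest chosen point. Every point of $\Omega^+\times\{\theta\}$ is joined to the $j$-th neighbourhood by a path of length at most $4\tau$ that misses the others. So this slice has diameter at most $C\tau$. Take $\tau$ small and identify $\Omega^+$ with $\Omega$. ∎

## 5. Filling a torus with an arbitrary metric

Let $n\ge3$ and $F=T^{n-1}$.

**Proposition 5.1.** *Let $\theta:F\to\mathbb R/\mathbb Z$ be given by a primitive integral linear form. Let $h_0,h_1$ be metrics on $F$ that agree on $\ker d\theta$, and let $\varepsilon>0$. For all large $R$, the cylinder $F\times[0,1]$ has a collared metric with $K\le\varepsilon$ and boundary metrics $R^2h_0$ and $R^2h_1$, in which every point is within distance $\varepsilon$ of $F\times\{1\}$.*

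*Proof.* It is enough to obtain the distance bound $C\varepsilon$. After an integral change of coordinates, write $F=N\times T^2$, where $N=T^{n-3}$ and the coordinates on $T^2$ are $(y,\theta)$.

Let $h_s$, $s\in\mathbb R$, be a smooth family of convex combinations of $h_0$ and $h_1$, equal to $h_0$ for $s\le0$ and to $h_1$ for $s\ge1$. Put $G=h_s+ds^2$ on $F\times\mathbb R$. Let $F_\theta$ denote a level set of $\theta$, and call $F_\theta\times\mathbb R$ a *page*. By hypothesis, the metric that $h_s$ induces on $F_\theta$ does not depend on $s$. So each page is a Riemannian product.

**Step 1: almost product charts.** For $q=(y,\theta)\in T^2$ put $N_q=N\times\{q\}$. Let $\psi_q(x,u)$ be the normal exponential map of the hypersurface $N_q$ inside $F_\theta$. Let $\nu$ be the unit normal field of the pages, and put
$$\Psi_q(x,u,s,z)=\exp^G_{(\psi_q(x,u),\,s)}(z\nu).$$
Write
$$\Psi_q^*G=G_q+b_q,\qquad G_q=h_0|_{N_q}+du^2+ds^2+dz^2.$$
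Because the pages are products, $b_q$ vanishes wherever $u=z=0$, for every $s$.

By compactness there are constants $\delta_0,C_1>0$, depending only on $G$, with the following properties. The normal exponential maps of all the $N_q\subset F_\theta$ and of all the pages are embeddings up to distance $\delta_0$. For $|u|,|z|\le\delta_0$ we have, with respect to $G_q$,
$$|b_q|\le C_1(|u|+|z|),\qquad|\nabla b_q|+|\nabla^2b_q|\le C_1.\tag{3}$$

**Step 2: arranging the charts.** Choose $\Lambda\ge1$ bounding the $G$-norms of $\partial_y,\partial_\theta,dy,d\theta$. For $r\le\delta_0$, the band $A_q(r)=\psi_q(N\times[-r,r])$ is the $r$-neighbourhood of $N_q$ in its level set. Within that level set,
$$\{|y-y_q|\le r/\Lambda\}\subset A_q(r)\subset\{|y-y_q|\le\Lambda r\}.\tag{4}$$

Fix an integer $m\ge10\Lambda^2$, and put
$$\tau=\frac{\varepsilon}{20m\Lambda^2},\qquad\delta=\frac1{5\Lambda p},\qquad J=m\Big\lceil\frac{\Lambda R}{\varepsilon}\Big\rceil .$$
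Here $p$ is a large integer, to be fixed in Step 3, and $R$ is chosen after $p$. The essential point is that $\tau$ depends on neither $p$ nor $R$. We use the staggered centres
$$q=\Big(\frac{i+j/m}{p},\ \frac jJ\Big),\qquad0\le i<p,\quad0\le j<J.$$

Choose a smooth disc $\Omega$ in the $(u,s)$-plane with
$$[-\delta/2,\delta/2]\times[0,1]\subset\Omega\subset[-\delta,\delta]\times[0,1].$$
As in §4, let $U_r$ be the $r$-neighbourhood of $\Omega\times\{0\}$ for the metric $R^2(du^2+ds^2+dz^2)$. For each centre $q$ define the *block* $B_q=\Psi_q(N\times U_{3\tau})$. For large $R$ the blocks have three properties.

(i) *They are embedded and pairwise disjoint.* Centres on the same page have $y$-coordinates at least $1/p$ apart. Since $4\Lambda\delta<1/p$, their bands $A_q(2\delta)$ are disjoint by (4). Hence so are their blocks, once $3\tau/R\le\delta$. On any block, $\theta$ differs from its value at the centre by at most $3\Lambda\tau/R$. For large $R$,
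$$\frac{6\Lambda\tau}{R}<\frac{\varepsilon}{2m\Lambda R}\le\frac1J .$$
So blocks on different pages are disjoint too.

(ii) *For $r\le3\tau$, the set $\Psi_q(N\times U_r)$ lies in $F\times[-r/R,\,1+r/R]$.* Indeed, $\Psi_q$ preserves the coordinate $s$ when $s\notin[0,1]$, and otherwise changes it by at most $|z|$.

(iii) *Every point of $F\times[0,1]$ is within $R^2G$-distance $\varepsilon$ of a block.* On $m$ consecutive chosen pages, the $y$-coordinates of the centres run through all multiples of $1/(mp)$. Also $1/(mp)\le\delta/(2\Lambda)$. By (4), changing only $\theta$, by at most $m/J$, takes any point into some $A_q(\delta/2)\times[0,1]\subset B_q$. This path has scaled length at most $\Lambda Rm/J\le\varepsilon$.

**Step 3: changing the metric.** Start with $R^2G$ on $F\times[-3\tau/R,\,1+3\tau/R]$. Its curvature is $O(R^{-2})$.

Let $\chi$ be a cutoff on $\mathbb R^3$ that is $0$ on $U_\tau$ and $1$ outside $U_{2\tau}$. By mollification we can arrange that its first and second derivatives in the scaled metric are at most $C/\tau$ and $C/\tau^2$. On each block, replace $R^2(G_q+b_q)$ by $R^2(G_q+\chi b_q)$. By (2) and (3),
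$$\|R^2\chi b_q\|_{R^2G_q}\le CC_1(1+\tau^{-2})(\delta+R^{-1}).$$
We now fix $p$, and then take $R$ large, so that the right side is as small as we wish. By (1), the new metric has $K\le\varepsilon$.

On $N\times U_\tau$ the metric is now exactly a Riemannian product. Apply Proposition 4.1 to the factor $U_\tau$. The other factor has curvature $O(R^{-2})$, so we still have $K\le\varepsilon$. By (ii), the metric is unchanged near both ends of the cylinder.

Each slice $\{x\}\times U_{3\tau}$ of a block now has diameter at most $C\tau$. It contains the point with $(u,s,z)=(0,\,1+3\tau/R,\,0)$, which lies on the upper end. By (iii), any point outside the blocks is joined to one by a path of old length at most $\varepsilon+3\tau$. The length of this path is unchanged until it first meets a block. So every point is within distance $C\varepsilon$ of the upper end. ∎

**Proposition 5.2.** *The manifold $Z=D^2\times T^{n-2}$ is shrinkable.*

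*Proof.* Let $x_1,\dots,x_{n-1}$ be coordinates on $F=\partial Z$, with $x_1$ along $\partial D^2$.

First consider the boundary metric $h_*=\sum dx_i^2$. Apply Corollary 4.2 once with $\Omega$ a disc bounded by the $x_1$-circle. For each $i=2,\dots,n-1$, apply it with $\Omega$ the product of the $x_i$-circle and an interval; this gives a metric on $F\times[0,1]$. Stack these $n-1$ pieces to form $Z$.

Each piece can be crossed in distance $\varepsilon$, and while crossing the $i$-th piece we may change $x_i$ at will. From any point we can move into the first piece and then move outwards, setting the coordinates to $0$ one after another. So every point is within $2n\varepsilon$ of the origin of $\partial Z$. This proves the assertion for $h_*$, and hence for its constant multiples.

Now let $h=\sum_{i,j}h_{ij}\,dx_i\,dx_j$ be arbitrary. Choose a constant $A>\max|h_{ij}|$, and then a large constant $c$. We have
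$$c\,h_*-h=\sum_{i<j}\sum_{\pm}\Big(A\mp\frac{h_{ij}}2\Big)(dx_i\pm dx_j)^2+\sum_i\big(c-h_{ii}-2A(n-2)\big)\,dx_i^2,$$
and all the coefficients are positive functions. Adding these $(n-1)^2$ terms one at a time gives a sequence of metrics from $h$ to $c\,h_*$. Consecutive metrics agree on $\ker d\theta$, where $\theta=x_i\pm x_j$ or $\theta=x_i$.

Start with a metric on $Z$ of small diameter and with boundary metric $R^2c\,h_*$. Attach the cylinders of Proposition 5.1 for this sequence, with their upper ends facing inwards. The boundary metric becomes $R^2h$, and the diameter increases by at most $2(n-1)^2\varepsilon$. ∎

## 6. Cutting and gluing

Let $X$ be a compact $n$-manifold. Let $\Sigma\subset X$ be a compact two-sided hypersurface that is *neat*: it is transverse to $\partial X$, and $\partial\Sigma=\Sigma\cap\partial X$. Either boundary may be empty.

Let $X'$ be the result of cutting $X$ along $\Sigma$ and straightening the corners. Its diffeomorphism type does not depend on the collars used for the straightening. The regluing map $q:X'\to X$ is Lipschitz, and it maps $\partial X'$ onto $Y=\partial X\cup\Sigma$.

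**Lemma 6.1.** *Let $h$ be a metric on $\partial X$ and let $\varepsilon>0$. There is a metric $h'$ on $\partial X'$ for which the following holds for all large $R$. There are a compact collared Riemannian manifold $J$ with boundary $(\partial X,R^2h)\sqcup(\partial X',R^2h')$, and a map $\pi:J\to Y$ equal to the inclusion on $\partial X$ and to $q$ on $\partial X'$, such that:*

1. *$K\le\varepsilon$ on $J$;*
2. *every fibre of $\pi$ has diameter at most $\varepsilon$;*
3. *$\pi$ has Lipschitz constant $O(1/R)$ with respect to any fixed metric on $X$;*
4. *the map $\pi\cup q:J\cup_{\partial X'}X'\to X$ is a uniform limit of diffeomorphisms that are the identity on $\partial X$.*

*Proof.* Assume $\varepsilon<1$. Put $t_0=\varepsilon/10$ and $E=\partial\Sigma$. In normal coordinates about $E\subset\partial X$ we have $h=e_v+dv^2$, where $e_v$ is a family of metrics on $E$. By changing $e_v$ for small $|v|$, we obtain a metric $\tilde h$ that equals $e_0+dv^2$ near $E$ and is as $C^0$-close to $h$ as we wish.

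On $\partial X\times[0,t_0]$ consider
$$R^2\big(\tilde h+\chi(t/t_0)(h-\tilde h)\big)+dt^2,\tag{5}$$
where $\chi$ is a fixed cutoff equal to $0$ near $0$ and to $1$ near $1$. By (1) and (2), its curvature is at most $Ct_0^{-2}\sup|h-\tilde h|+O(1/R)$. Fix $\tilde h$ so that this is less than $\varepsilon$ for large $R$.

Choose a collared metric on $\Sigma$ with boundary metric $e_0$. The manifold $\partial X'$ consists of $(\partial X,\tilde h)$ cut along $E$, together with two copies of $\Sigma$. These pieces are collared, so they define a smooth metric $h'$ on $\partial X'$.

Take the two cylinders
$$\big(\partial X\times[0,t_0],\ R^2\tilde h+dt^2\big),\qquad\big(\partial X'\times[0,t_0],\ R^2h'+dt^2\big),$$
and identify points with $t=0$ whenever they have the same image in $Y$. A point of $Y\setminus E$ has exactly two preimages. Near it two product collars are glued by an isometry, so the metric is smooth there, with curvature $O(R^{-2})$.

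A point of $E$ has three preimages. Near $E$, the glued space is the Riemannian product of $(E,R^2e_0)$ with a neighbourhood of the vertex of a flat cone. This cone is made of three half-planes glued cyclically along boundary rays, so its angle is $3\pi$. It is isometric to $\mathbb C$ with the metric $|w|\,|dw|^2$. Replace this by
$$e^{\varphi}|dw|^2,\qquad\varphi=\widetilde{\max}(\log|w|,\,-T),$$
with $T$ large. The function $\varphi$ is smooth and subharmonic, so the new metric is smooth and has $K\le0$. It is at least as large as the cone metric. The two differ only on a disc whose diameter tends to $0$ as $T\to\infty$.

Finally, attach the cylinder (5) to the free copy of $\partial X$. This defines $J$, and property 1 holds. Let $\pi$ be the map that forgets the interval coordinates. Before smoothing, its fibres are segments or tripods of diameter at most $3t_0$. So property 2 holds for large $T$. Property 3 holds on each cylinder, and it survives the smoothing because that only increases lengths.

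Away from $E$, the map $\pi\cup q$ collapses a collar of $\partial X$ and a bicollar of $\Sigma$. Near $E$ it is the product of $\mathrm{id}_E$ with a planar model. In that model $X$ is a half-plane, $\Sigma$ is a ray, and a regular neighbourhood of the T-shaped graph $Y$ is collapsed onto $Y$. Thus $J$ can be identified with a regular neighbourhood of $Y$ in $X$, with complement $X'$. Taking this neighbourhood thin gives property 4. ∎

**Corollary 6.2.** *If $X$ is connected and every component of $X'$ is shrinkable, then $X$ is shrinkable.*

*Proof.* Given $h$ and $\varepsilon$, take $h'$ from Lemma 6.1. For large $R$, give each of the $k$ components of $X'$ a collared metric with boundary metric $R^2h'$, with $K\le\varepsilon$, and with diameter at most $\varepsilon$. Glue them to $J$.

Every fibre of $\pi$ meets $\partial X'$, so every point of $J$ is within $\varepsilon$ of $X'$. Two components whose images under $q$ intersect are within $\varepsilon$ of each other. As $X$ is connected, the diameter is at most $(2k+1)\varepsilon$. ∎

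**Lemma 6.3.** *Let $X$ be a shrinkable $n$-manifold, $n\ge3$. Let $X^+=X\cup H$ be obtained by attaching a handle of index $k$, where $1\le k\le n-1$. Then $X^+$ is shrinkable.*

*Proof.* Let $A\cong S^{k-1}\times D^{n-k}$ be a slightly enlarged attaching region in $\partial X$. Its boundary is nonempty. The manifold $T^{n-2}\times[0,1]$ embeds in $\mathbb R^{n-1}$. Choose a copy $A'$ of it inside a small ball of $\partial X\setminus A$ near $\partial A$. Join $A'$ to $A$ by one band $[0,1]\times D^{n-2}$, and call the union $B$.

Let $B\times[0,1]$ be the corresponding part of a collar of $\partial X$ in $X$, and put $Z'=H\cup(B\times[0,1])$. After rounding corners, the frontier of $Z'$ in $X^+$ is a neat two-sided hypersurface. Cutting along it gives $Z'$ and a manifold diffeomorphic to $X$.

Now $H\cup(A\times[0,1])$ is an $n$-ball, and $A'\times[0,1]\cong T^{n-2}\times D^2$. The manifold $Z'$ is the boundary connected sum of these two, so $Z'\cong Z$. Apply Proposition 5.2 and Corollary 6.2. ∎

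**Proof of Theorems C and A.** Let $X$ be compact and connected, of dimension $n\ge3$. Choose disjoint copies $Z_0,Z_1$ of $Z$ inside a ball in the interior of $X$. They are tubular neighbourhoods of submanifolds of codimension two. So $W=X\setminus\operatorname{int}(Z_0\cup Z_1)$ is connected.

Regard $W$ as a cobordism from $\partial Z_0$ to $\partial Z_1\sqcup\partial X$. A connected cobordism with both ends nonempty has a handle decomposition without handles of index $0$ or $n$; see [Mi, Theorem 8.1], applied from both ends. By Proposition 5.2 and repeated use of Lemma 6.3, $Z_0\cup W$ is shrinkable.

Cutting $X$ along $\partial Z_1$ gives $Z_0\cup W$ and $Z_1$. By Corollary 6.2, $X$ is shrinkable. ∎

## 7. Approximating distance functions

We now prove Theorem B. We cut $M$ into small cells and shrink each one. We then surround each shrunken cell by a collar, so that crossing it costs about its original diameter. Fix a small $\eta>0$.

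**Step 1: the cells.** Cover $M$ by the interiors of finitely many smooth closed balls of $g$-diameter less than $\eta$, whose boundary spheres are in general position. The complement of the spheres has finitely many components, which we call *chambers*. Each has diameter less than $\eta$.

For each pair of distinct chambers, choose an embedded arc from a point of one to a point of the other. Take its length to exceed the distance between its endpoints by less than $\eta$. Since $n\ge3$, we may take the arcs pairwise disjoint, transverse to the spheres, and disjoint from the pairwise intersections of the spheres.

Thicken the arcs to thin disjoint closed balls, called *tubes*. Slice each tube by cross-sectional discs, disjoint from the spheres, into *beads* of diameter less than $\eta$. By taking the tubes thin we arrange the following:

- the sum of the diameters of the beads of a tube exceeds the length of its arc by less than $\eta$;
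- the boundaries of the tubes are transverse to the spheres and miss their pairwise intersections;
- each chamber stays connected when the tubes are removed, since the arcs have codimension at least two.

Call the closure of what remains of a chamber a *room*. The *cells* are the rooms and the beads. They cover $M$, each has diameter at most $\eta$, and every bead meets a room. Let $N_0$ be the number of cells. (Thin tubes are used in a similar way to prescribe distances in [FO].)

By a *chain* we mean a sequence of cells in which consecutive cells intersect. The cells have the following property.

$(*)$ *Any $x,y\in M$ are joined by a chain of at most $N_0+4$ cells whose diameters sum to at most $d_g(x,y)+10\eta$.*

To see this, pass from each of $x$ and $y$ to a room, through a bead if necessary. This uses at most four cells. If the two rooms differ, join them by the beads of the corresponding tube. The diameters of those beads sum to at most $d_g(x,y)+6\eta$.

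**Step 2: cutting.** Cut $M$ along the boundaries of the tubes, then along the slicing discs, and then along the part of each sphere outside the tubes, one sphere at a time. This gives manifolds $X_0=M,X_1,\dots,X_r$ and regluing maps $q_i:X_{i+1}\to X_i$. The composite $Q:X_r\to M$ maps the components of $X_r$ onto the cells.

By transversality, the cutting hypersurfaces have mutually compatible bicollars. At each stage we straighten corners compatibly with the bicollars of the hypersurfaces not yet cut. In the proof of Lemma 6.1, we also choose the metric on $\Sigma$ to be a product with respect to those bicollars, near the corresponding hypersurfaces. This is possible using a partition of unity that is constant in the collar directions there.

With these choices, the next hypersurface is always neat, and the boundary metric is already a product near its boundary. So we can take $\tilde h=h$ at every stage. We obtain fixed metrics $h_i$ on $\partial X_i$ such that Lemma 6.1 applies with $h=h_i$ and $h'=h_{i+1}$, for any value of its parameter $\varepsilon$.

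**Step 3: the new metric.** Let $0<\varepsilon'\le\varepsilon$, and let $R$ be large. Lemma 6.1, with parameter $\varepsilon'$, gives manifolds $J_i$ and maps $\pi_i:J_i\to X_i$ for $0\le i<r$.

For each component $P$ of $X_r$, put $w_P=\operatorname{diam}_gQ(P)$. By Theorem C, $P$ has a collared metric with boundary metric $R^2h_r$, with $K\le\varepsilon'$, and with diameter at most $\varepsilon'$. Attach a product collar of length $w_P/2$, and identify the result with $P$ relative to the boundary. Now $P$ has diameter at most $w_P+\varepsilon'$.

Define $M_r=X_r$ and $\Phi_r=\mathrm{id}$. For $i<r$ define
$$M_i=J_i\cup_{\partial X_{i+1}}M_{i+1},\qquad\Phi_i=\pi_i\cup(q_i\circ\Phi_{i+1}):M_i\to X_i.$$
Then $M_0$ is a closed Riemannian manifold with $K\le\varepsilon'$. Write $d'$ for its distance function and $\Phi=\Phi_0$. By property 4 of Lemma 6.1 and downward induction, $\Phi:M_0\to M$ is a uniform limit of diffeomorphisms.

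**Step 4: the lower bound.** For large $R$, the map $\Phi$ does not increase lengths in any $J_i$, by property 3.

Consider a path in a component $P$ with endpoints $a,b\in\partial P$. If it leaves the attached collar, its length is at least $w_P\ge d_g(\Phi a,\Phi b)$. If it stays in the collar, its length is at least $R\,d_{h_r}(a,b)$. For large $R$ this is again at least $d_g(\Phi a,\Phi b)$, because $Q$ is Lipschitz.

Splitting paths at $\partial X_r$, we obtain $d_g(\Phi a,\Phi b)\le d'(a,b)$ whenever $a$ and $b$ lie outside the interior of $X_r$. Since cells have diameter at most $\eta$, it follows that for all $a,b\in M_0$,
$$d_g(\Phi a,\Phi b)\le d'(a,b)+2\eta.\tag{6}$$

**Step 5: the upper bound.** Let $D_i$ be the supremum of the diameters of the fibres of $\Phi_i$. A fibre of $\Phi_i$ is either a single fibre of $\Phi_{i+1}$, or the union of a fibre of $\pi_i$ with fibres of $\Phi_{i+1}$ that meet it. Hence $D_i\le2D_{i+1}+\varepsilon'$. As $D_r=0$, we get $D_0\le2^r\varepsilon'$.

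Every point in the preimage of a cell $Q(P)$ lies in the same fibre of $\Phi$ as some point of $P$. So this preimage has diameter at most $w_P+(1+2^{r+1})\varepsilon'$. Intersecting cells have intersecting preimages. By $(*)$,
$$d'(a,b)\le d_g(\Phi a,\Phi b)+10\eta+(N_0+4)(1+2^{r+1})\varepsilon'.\tag{7}$$

The numbers $N_0$ and $r$ were fixed before $\varepsilon'$, so we may assume the last term is at most $\eta$. Transport the metric of $M_0$ to $M$ by a diffeomorphism within $g$-distance $\eta$ of $\Phi$. By (6) and (7), the resulting metric $g'$ satisfies $|d_{g'}-d_g|\le13\eta$, and it has $K\le\varepsilon$. Taking $\eta\le\varepsilon/13$ proves Theorem B. ∎
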